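\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pr}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{unremark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Em}[1]{\textbf{#1}}
\newcommand{\ip}[2]{\langle #1 , #2 \rangle}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\torus{{\bf T}}
\def\zz{{\bf z}}
\def\rr{{\bf r}}
\def\sv{{\bf s}}
\def\UU{{\cal U}}
\def\EE{{\cal E}}
\def\QQ{{\cal Q}}
\def\HH{{\cal H}}
\def\PP{{\cal P}}
\def\Gt{\widetilde{G}}
\def\ev{{\rm ev}}
\def\odd{{\rm odd}}
\def\ee{\varepsilon}
\def\ind{\mathop{\rm ind}\nolimits}
\def\sig{\mathop{\rm sig}\nolimits}
\def\osc{\mathop{\rm osc}\nolimits}
\def\rank{\mathop{\rm rank}\nolimits}
\def\diag{\mathop{\rm diag}\nolimits}
\def\Cox{\hfill $\Box$ \medskip}

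\begin{document}

\begin{titlepage}
\begin{center}
{\large \bf A classification of quantum random walks in every dimension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vfill

{\bf ABSTRACT:} \hfill \\[2ex]
A quantum random walk on $\Z^d$ is built from a coin and a shift.  We ask
whether every translation invariant unitary evolution of finite range is
a finite product of such steps, once idle chiralities are adjoined.  For
$d=1$ this is classical.  We prove that it is true for $d \leq 5$ and
false for $d \geq 6$, and we find all the obstructions: they form the
finite group $\bigoplus_{m \geq 3} (\Z / 2^{m-2})^{\binom{d}{2m}}$.
Together with the drift, the obstruction also decides which pairs of
walks can be joined by a one-parameter family.  The proofs rest on a
cancellation theorem for Hermitian forms over Laurent polynomial rings,
which reduces these questions to algebraic $L$-theory.
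\vfill
\end{titlepage}

\section{Introduction} \label{sec:intro}

\subsection{Overview}

Consider a quantum particle on $\Z^d$ with $k$ internal states, or
{\em chiralities}.  Suppose that one step of its evolution is unitary,
commutes with translations, and moves the particle a bounded distance.
The generating function of the step is then a $k \times k$ matrix
$U(\zz)$ of Laurent polynomials in $d$ variables, unitary on the unit
torus.  We call any such matrix a {\em walk}.  The obvious examples are
{\em coins}, which are constant unitary matrices, and {\em shifts}, which
are diagonal matrices of monomials.

A quantum random walk (QRW), as introduced in~\cite{ADZ93}, is the
product $DC$ of a shift and a coin.  Baryshnikov, Brady, Bressler and
Pemantle~\cite{BBBP11} found the limit shapes and amplitudes for several
one-parameter families of planar QRW.  They start from the toral
structure of the variety $\det (I - t DC) = 0$, which depends only on
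unitarity, and much of the later asymptotic theory is stated for general
walks~\cite{Sak19,CJWW24}.  Examples, however, are nearly always made by
multiplying coins and shifts.  Two questions therefore underlie the
subject.  Are there any other walks?  When can two walks be joined by a
one-parameter family?

In one dimension both answers are known.  Every walk is a product of
coins and shifts, and the exponent of the monomial $\det U$, which we
call the {\em drift}, is the only deformation
invariant~\cite{Vai93,GNVW12,CGW22}.  The proof lowers the degree one
step at a time, and this procedure fails already in the
plane~\cite{VL94,NKK23}.  As is customary in index theory, we allow
{\em idle} chiralities to be adjoined, that is, we identify $U$ with
$U \oplus I$.  Proposition~\ref{pr:two} shows that some such allowance is
necessary.

Several partial results bear on higher dimensions.  The doubling argument
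of~\cite{ANW11} implements a causal evolution together with its inverse
by local gates.  Read~\cite{Rea17} observed that finite range forces the
usual topological invariants, other than the drift, to vanish.  This
suggests that all walks factor, but it yields no factorization.  The
closest analogue of our results is Haah's classification of Clifford
cellular automata by $L$-theory~\cite{Haa22}, which concerns symplectic
matrices in finite characteristic.  We know of no earlier answer to
either question for any $d \geq 2$.  In this paper we answer both in every
dimension.

\subsection{Methods}

The difficulty is positivity.  The group of walks contains no unipotent
matrix except the identity, so row reduction is unavailable.
Approximation does not help directly, because making a nearly unitary
matrix exactly unitary by polar decomposition destroys finite range.  By
contrast, isometries of the indefinite form
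$|a_1|^2 + \cdots + |a_p|^2 - |b_1|^2 - \cdots - |b_q|^2$ are well
understood through the work of Novikov and Ranicki~\cite{Nov70,Ran73}.
We therefore adjoin negative directions, factor the walk in the larger
group, and then remove the negative directions again.

The removal is the new step.  Over $\C$ it would be Witt's cancellation
theorem.  Over Laurent polynomials, Witt's argument still applies to two
families of negative vectors whose inner products happen to be constant.
We show that any continuous motion of the negative directions can be
imitated by a finite chain of such pairs, and that any homotopy of
motions can be imitated as well.  Each small error is absorbed exactly,
in new positive coordinates, by writing a positive trigonometric
polynomial as a sum of squares.  Every obstruction to factorization thus
comes from a loop of continuous maps from the torus to a unitary group.

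We borrow several tools.  These are oblivious amplitude
amplification~\cite{BCC14}, Dritschel's theorem on sums of
squares~\cite{Dri04}, and the flow of a walk across a
hyperplane~\cite{Kit06,GNVW12}.  Studying a group through its action on a
complex of frames is familiar from homological stability~\cite{Vog81}.
The powers of two in our answer come from a known discrepancy between
$L$-theory and topological $K$-theory; see~\cite{LN18}.

\subsection{Results}

Call a walk $U$ {\em factorable} if $U \oplus I$ is a finite product of
coins and shifts for an identity matrix of some size.  We attach to every
walk an index in the group
\begin{equation} \label{eq:group}
\Gamma^\ev_d \cong \bigoplus_{m \geq 3}
   \left ( \Z / 2^{m-2} \Z \right )^{\binom{d}{2m}} \, .
\end{equation}
The index is additive under products and takes every value.  Our main
theorem states that {\em a walk is factorable if and only if its index is
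zero}.  The first few groups are as follows.
\begin{center}
\begin{tabular}{c|cccc}
$d$ & $1,2,3,4,5$ & $6$ & $7$ & $8$ \\ \hline
$\Gamma^\ev_d$ & $0$ & $\Z/2$ & $(\Z/2)^7$ & $(\Z/2)^{28} \oplus \Z/4$
\end{tabular}
\end{center}

In dimensions up to five, then, every walk is exactly a finite sequence
of QRW steps, with no change of lattice.  Moreover, two walks lie in a
common one-parameter family if and only if they have the same drift.

In dimension six there is a walk that is not factorable, although its
square is.  It cannot be deformed to a factorable walk through walks of
bounded range, and it does not become factorable when lattice sites are
grouped into larger cells.

A consequence for the setting of~\cite{BBBP11} is that QRW's already
exhibit all possible pole varieties.  In any dimension, the pole variety
of any walk is that of a single QRW, up to a change of time scale and
flat components.  We also classify the projections of finite range; here
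the first obstruction appears in dimension five.

We do not determine the least number of idle chiralities needed.  In
particular, we do not know whether any are needed when $k \geq 3$.

\subsection{Summary}

The paper has two main parts.
\begin{enumerate}
\item Theorem~\ref{th:transport} is the cancellation theorem, and
Theorem~\ref{th:positive} deduces from it the stable classification of
positive Hermitian forms over Laurent polynomials.
\item Theorems~\ref{th:main} and~\ref{th:deform} classify walks up to
coins and shifts, and up to deformation.
\end{enumerate}
Section~\ref{sec:prelim} collects what we need about walks, Hermitian
forms, $K$-theory and Witt groups.  Section~\ref{sec:forms} proves the
general results on forms.  Section~\ref{sec:app} applies them to walks
and constructs the six-dimensional example.

\subsection{Table of notation}

\begin{tabular}{lll}
Notation & Meaning & Location \\ \hline
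$A = A_d$, $\torus$ & Laurent polynomials, unit torus
   & Section~\ref{ss:QRW} \\
$\UU$, $\EE$, $\QQ$ & walks, factorable walks, their quotient
   & Section~\ref{ss:QRW} \\
$I_{p,q}$, $G_q$, $G$ & standard form and its isometry groups
   & Section~\ref{ss:frames} \\
$v_0$, $v^\perp$ & standard frame, complement of a frame
   & Section~\ref{ss:frames} \\
$\Lambda$, $\xi_J$ & $K$-theory of the torus and its basis
   & Section~\ref{ss:K} \\
$n(J)$, $\Gamma^\ev_d$, $\Gamma^\odd_d$ & orders and obstruction groups
   & Equation~\eqref{eq:Gamma} \\
$L_0$, $L_1$, $\sig$ & Witt groups and signature & Section~\ref{ss:Witt} \\
$\Gt$, $\rho$ & isometries with paths, and their map to $\QQ$
   & Section~\ref{ss:transport} \\
$\ee (M)$ & invariant of a positive form & Theorem~\ref{th:positive} \\
$\ind U$ & index of a walk & Equation~\eqref{eq:ind}
\end{tabular}

\section{Preliminaries} \label{sec:prelim}

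\subsection{Quantum random walks} \label{ss:QRW}

Let $A = A_d := \C [z_1^{\pm 1} , \ldots , z_d^{\pm 1}]$, and let
$\torus$ be the torus on which $z_j = e^{i \theta_j}$ with $\theta_j$
real.  For a matrix $X$ over $A$, let $X^*$ be the matrix over $A$ that
agrees on $\torus$ with the conjugate transpose of $X$.  Let $\|X\|$ be
the maximum over $\torus$ of the operator norm.

A \Em{walk} is a square matrix $U$ over $A$ with $U^* U = I$.  The
coefficient of $\zz^\rr$ in $U_{ij}$ is the amplitude for moving by $\rr$
while passing from chirality $j$ to chirality $i$.  The determinant is a
unit of $A$, so it equals $\lambda \zz^\sv$ for some $\lambda \in \C$ and
some $\sv \in \Z^d$, called the \Em{drift}.  Identifying $U$ with
$U \oplus I$ makes the walks of all sizes into a group $\UU$.  Let $\EE$
be the subgroup generated by the coins and the shifts
$\diag (\zz^{\sv_1} , \ldots , \zz^{\sv_k})$.  Its elements are the
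\Em{factorable} walks.

Our first proposition explains why idle chiralities are allowed.  It is
not used later.  Related examples appear in~\cite{VL94,NKK23}.

\begin{pr} \label{pr:two}
There is a planar walk of size two that is not a product of coins and
shifts of size two.
\end{pr}

\noindent{\sc Proof:} Call the variables $x,y$ and let $D := \diag(y,1)$.
A product of coins and shifts of size two can be written as
$y^n g_0 D g_1 \cdots D g_m$, where the $g_i$ are walks in $x$ alone.
Take $m$ minimal.  If $0<i<m$ then $(g_i)_{11} \neq 0$, for otherwise
$g_i$ is antidiagonal and $D g_i D = y g_i$.  Hence, when $m \geq 1$, the
columns of the leading coefficient in $y$ are multiples of the first
column of $g_0$, which is a unit vector of Laurent polynomials.

Now put $u_\pm := (1 \pm x)/2$ and
$$\alpha := \frac{3 u_+ y + 4 u_-}{5} , \quad
  \beta := \frac{4 u_+ y - 3 u_-}{5} , \quad
  a := \alpha^3 , \quad
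  b := y \beta \, (\alpha \alpha^* - e^{2 \pi i/3}) .$$
With $s := |\alpha|^2 = 1 - |\beta|^2$ we have
$|a|^2 + |b|^2 = s^3 + (1-s)(s^2+s+1) = 1$.  The matrix with columns
$(a,b)$ and $y^3 (-b^* , a^*)$ is therefore a walk, with powers of $y$
running from $0$ to $3$.  The first column of its leading coefficient is
a nonzero multiple of $(9 u_+ , 16 u_-^*)$.  These two entries are
coprime, and $81 |u_+|^2 + 256 |u_-|^2$ is not a unit.  No unit vector of
Laurent polynomials is therefore proportional to this column. \Cox

The next proof is oblivious amplitude amplification~\cite{BCC14},
followed by a standard commutator identity.

\begin{pr} \label{pr:comm}
The group $\EE$ contains the commutator subgroup of $\UU$.
\end{pr}

\noindent{\sc Proof:} Let $U = \sum_{j=1}^N C_j \zz^{\sv_j}$ be a walk of
size $k$, so that $\sum_j C_j C_j^* = I$.  Choose $m \geq 1$ so large
that $\phi := \pi / (4m+2)$ satisfies
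$\lambda := \sqrt{N} \sin \phi \leq 1$.  Let $X$ be the column with
blocks $\lambda C_1^* , \ldots , \lambda C_N^* , \sqrt{1-\lambda^2}\, I$,
and let $Y$ be the column with blocks
$N^{-1/2} I , \ldots , N^{-1/2} I , 0$.  These are constant isometries,
and
$$X^* \diag (\zz^{\sv_1} I , \ldots , \zz^{\sv_N} I , I) \, Y
   = (\sin \phi) \, U .$$
Completing $X$ and $Y$ to coins, we obtain $V \in \EE$ with upper left
block $(\sin \phi) U$.

Let $\iota$ be the inclusion of the first $k$ coordinates.  Then
$V \iota = \iota U \sin \phi + \kappa \cos \phi$, where
$\kappa^* \kappa = I$ and $\iota^* \kappa = 0$.  Put
$f(\alpha) := \iota U \sin \alpha + \kappa \cos \alpha$.  The coin
$R := I - 2 \iota \iota^*$ sends $f(\alpha)$ to $f(-\alpha)$, and
$R' := - V R V^* = 2 f(\phi) f(\phi)^* - I$ sends $f(\alpha)$ to
$f(2\phi - \alpha)$.  Consequently
$(R'R)^m V \iota = f(\pi/2) = \iota U$.  A walk with first block column
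$\iota U$ is block diagonal, so $U \oplus U' \in \EE$ for some walk $U'$.

Given walks $U_1 , U_2$ of the same size, it follows that
$U_1 \oplus U_1' \oplus I$ and $U_2 \oplus I \oplus U_2'$ lie in $\EE$.
Their commutator is $[U_1 , U_2] \oplus I \oplus I$. \Cox

Thus $\EE$ is normal and $\QQ := \UU / \EE$ is an abelian group, which we
write additively.  Our goal is to compute it.

\subsection{Hermitian forms and frames} \label{ss:frames}

We use two classical facts about $A$, for which see~\cite{BHS64}.  Every
finitely generated projective $A$-module is stably free.  Also, $K_1(A)$
is the group of units; that is, a matrix over $A$ of determinant one
becomes a product of elementary matrices when an identity block is
adjoined.  We also need the following result of~\cite{Dri04}, whose short
proof we recall.

\begin{lem}[sums of squares] \label{lem:sos}
If a Hermitian matrix $h$ over $A$ is positive definite on $\torus$, then
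$h = X^* X$ for some rectangular matrix $X$ over $A$.
\end{lem}

\noindent{\sc Proof:} Divide each coefficient $h_\rr$ by
$\prod_j (1 - |r_j|/N)$.  For large $N$ the resulting polynomial $h'$ is
still positive definite, so the block Toeplitz matrix
$T := (h'_{\sv - \sv'})$, indexed by $\{ 0 , \ldots , N-1 \}^d$, is
positive.  If $Z$ is the column with blocks $\zz^{-\sv} I$, then
$h = N^{-d} Z^* T Z$.  Take $X := N^{-d/2} T^{1/2} Z$. \Cox

A \Em{form} is a finitely generated projective module $M$ with a
Hermitian pairing that identifies $M$ with its dual.  It is
\Em{positive} if it is positive definite at each point of $\torus$.  An
isometrically embedded form is always an orthogonal direct summand.  Let
$I_{p,q}$ denote $A^{p+q}$ with the diagonal pairing having $p$ entries
$+1$ and $q$ entries $-1$, and let $I_p := I_{p,0}$.  Write $-M$ for $M$
with the opposite pairing.  If $M$ is free of rank $n$, then
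$M \oplus -M$ is hyperbolic, hence isometric to $I_{n,n}$.

Let $G_q$ be the union over $p$ of the isometry groups of $I_{p,q}$, and
let $G := \bigcup_q G_q$.  For matrices $v,w$ whose columns lie in
$I_{p,q}$, let $\ip{v}{w}$ be the matrix of inner products.  A \Em{frame}
is a $(p+q) \times q$ matrix over $A$ of the form
$$v = \begin{pmatrix} X \\ Y \end{pmatrix} , \qquad
  \ip{v}{v} = X^* X - Y^* Y = -I .$$
At each point of $\torus$ a frame spans a maximal negative subspace, so
its orthogonal complement $v^\perp$ is a positive form.  The standard
frame $v_0$ has $X = 0$ and $Y = I$.  Its stabilizer in $G_q$ is $\UU$.

We increase $p$ freely by adjoining zero rows; the added coordinates are
called {\em new}.  We may also increase $q$, by adjoining a negative basis
vector as a further column.  A \Em{continuous frame} satisfies the same
equation, with entries that are merely continuous functions on $\torus$.

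\begin{lem} \label{lem:dense}
Every continuous frame is a uniform limit of frames.
\end{lem}

\noindent{\sc Proof:} Let $u$ be a continuous frame and let
$0 < \delta < 1/2$.  If a matrix $u'$ over $A$ is near enough to
$(1+\delta) u$, then $h := - \ip{u'}{u'} - I$ is positive definite with
$\|h\| \leq 3 \delta$.  Write $h = X^* X$ and append $X$ to $u'$ in new
coordinates.  The result is a frame within $O(\sqrt{\delta})$ of $u$.
\Cox

\subsection{Topological $K$-theory} \label{ss:K}

A reference for this section is~\cite{Ati67}.  The ring
$K^0 (\torus) \oplus K^1 (\torus)$ is the exterior algebra
$\Lambda = \Lambda^\ev \oplus \Lambda^\odd$ over $\Z$ on the classes
$\xi_j \in K^1$ of the functions $z_j$.  It has a basis of products
$\xi_J$ indexed by the subsets $J$ of $\{ 1 , \ldots , d \}$.  Define
\begin{equation} \label{eq:Gamma}
n(J) := 2^{\max \{ \lceil |J|/2 \rceil - 2 , \, 0 \}} , \qquad
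\Gamma^\ev_d := \bigoplus_{|J| \text{ even}} \Z / n(J) , \qquad
\Gamma^\odd_d := \bigoplus_{|J| \text{ odd}} \Z / n(J) .
\end{equation}
We regard these groups as the quotients of $\Lambda^\ev$ and
$\Lambda^\odd$ by the elements $n(J) \xi_J$.  Removing the largest
element from a nonempty even set $J$ does not change $n(J)$, so
\begin{equation} \label{eq:split}
\Gamma^\ev_d \cong \bigoplus_{j=1}^d \Gamma^\odd_{j-1} \, .
\end{equation}

The lower block $Y$ of a continuous frame $v$ is pointwise invertible,
and we let $[v] \in \Lambda^\odd$ be its class.  Since $Y$ is a unitary
matrix times $(I + X^* X)^{1/2}$, the space of continuous frames
deformation retracts onto the space of maps $\torus \to U(q)$.  As
$q \to \infty$, its components are thus classified by $[v]$.  By Bott
periodicity its fundamental group at $v_0$ becomes $\Lambda^\ev$.

Let $W$ be a continuous family of isometries of signature $(p,q)$.  Its
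diagonal blocks $W_+$ and $W_-$ are pointwise invertible.  Because
$U(p,q)$ deformation retracts onto $U(p) \times U(q)$, the maps
$W \mapsto [W_\pm] \in K^1$ are homomorphisms, and
\begin{equation} \label{eq:blocks}
[W_+] + [W_-] = [W] , \qquad [Wv] = [W_-] + [v] .
\end{equation}
The orthogonal splittings of a Hermitian space into positive and negative
parts form a contractible space.  Hence $[W_\pm]$ may be computed from
any continuous splitting.  For the same reason, a form $M$ has well
defined positive and negative bundles $M_\pm$ over $\torus$.

The following computation of a Steinberg symbol is standard.

\begin{lem} \label{lem:symbol}
For $i \neq j$, let $w_1 (t)$ and $w_2 (t)$ be paths of maps
$\torus \to U(3)$ leading from $I$ to $\diag (z_i , z_i^{-1} , 1)$ and to
$\diag (z_j , 1 , z_j^{-1})$ respectively.  Then the loop
$\ell (t) := [w_1 (t) , w_2 (t)]$ represents $\pm \xi_i \xi_j$.
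\end{lem}

\noindent{\sc Proof:} Such paths exist because $SU(3)$ is simply
connected.  Use the two commuting diagonal matrices as gluing maps for a
bundle on $S^1 \times S^1 \times \torus$.  This bundle is
$\PP_1 \PP_2 \oplus \PP_1^{-1} \oplus \PP_2^{-1}$, where $\PP_1$ and
$\PP_2$ are line bundles with classes $1 + s_1 \xi_i$ and
$1 + s_2 \xi_j$, and $s_1 , s_2$ generate $K^1$ of the two circles.  Its
class is $3 + s_1 \xi_i s_2 \xi_j$.  The paths trivialize it over
$(S^1 \vee S^1) \times \torus$.  It is therefore pulled back from the
bundle on $S^2 \times \torus$ whose clutching function is $\ell^{\pm 1}$.
The Bott class of $S^2$ pulls back to $\pm s_1 s_2$, and the lemma
follows. \Cox

\subsection{Witt groups} \label{ss:Witt}

In this section $B$ is a Laurent polynomial ring over $R$, where $R$ is
either $\C$ or the ring $\C \{ t \}$ of convergent power series with
$t^* = t$.  The second case is needed only for Theorem~\ref{th:deform}.
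Both rings $R$ are regular and local, so finitely generated projective
$B$-modules are stably free.  Forms and the group $G = G(B)$ are defined
as before.

The group $L_0 (B)$ is the Grothendieck group of forms modulo $I_{1,1}$.
Each class is represented by a form, and two forms of equal rank have the
same class exactly when they become isometric after adding some
$I_{n,n}$.  To define $L_1 (B)$, use a basis in which $I_{n,n}$ has Gram
matrix $\left(\begin{smallmatrix} 0&I\\I&0 \end{smallmatrix}\right)$.
Each $g \in GL_n (B)$ then gives an isometry
$H(g) := g \oplus (g^*)^{-1}$.  The group $L_1 (B)$ is the quotient of
$G / [G,G]$ by the classes of the $H(g)$.  Tensor product makes $L_0$ a
ring and $L_1$ a module over it.

For $B = R$ we have
\begin{equation} \label{eq:base}
L_0 (R) = \Z , \qquad L_1 (R) = 0 .
\end{equation}
Indeed, forms over $R$ can be diagonalized with entries $\pm 1$.  A
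constant isometry is some $H(\lambda)$ times an element of the perfect
group $SU(n,n)$.  An isometry equal to $I$ at $t=0$ is, by block
elimination, a product of some $H(g)$ and two block triangular unipotent
isometries.  Each of the latter is conjugate to its square, and so is a
commutator.

These groups are the $L$-groups of Wall~\cite{Wal70}.  The usual
distinctions disappear here: quadratic and Hermitian forms agree since
$1/2 \in B$; multiplication by $i$ exchanges Hermitian and skew-Hermitian
forms, so that the period is two; and the free and projective groups
coincide.  We quote the following theorem
from~\cite{Nov70} and~\cite[Theorem~1.1]{Ran73}.  The map $\sigma$ in it
is multiplication by the symmetric signature of the circle~\cite{Ran80}.

\begin{thm}[Novikov, Ranicki] \label{th:NR}
For $n \in \Z/2$ there is an isomorphism $\sigma$ from $L_{n-1} (B)$ onto
the kernel of the split surjection $L_n (B[z^{\pm 1}]) \to L_n (B)$ given
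by $z \mapsto 1$.  It is natural in $B$ and linear over $L_0 (B)$.
\end{thm}

Over $A$, define the \Em{signature} of a form or of an isometry by
$$\sig M := [M_+] - [M_-] \in \Lambda^\ev , \qquad
  \sig W := [W_+] - [W_-] \in \Lambda^\odd .$$
These descend to $L_0 (A)$ and $L_1 (A)$, and they respect tensor
products with forms.

\begin{pr} \label{pr:sig}
The group $L_0 (A) \oplus L_1 (A)$ is free abelian, with a basis
$\{ \sigma_J \}$ such that
$\sig \sigma_J = \pm 2^{\lfloor |J|/2 \rfloor} \xi_J$.  In particular,
$\sig$ is injective.
\end{pr}

\noindent{\sc Proof:} Let $\sigma_J$ be obtained from the form $I_1$ by
applying $\sigma$ in the variables $z_j$, $j \in J$, in increasing order.
By~\eqref{eq:base} and Theorem~\ref{th:NR}, these elements form a basis.

When $d=1$, the element $\sigma_{\{1\}}$ generates $L_1$.  The isometry
$\diag (z_1 , 1)$ of $I_{1,1}$ has signature $\xi_1$, so
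$\sig \sigma_{\{1\}} = \pm \xi_1$.

When $d=2$, the elements $I_1$ and $\sigma_{\{1,2\}}$ generate $L_0$.
Forms are stably free, so
\begin{equation} \label{eq:rank}
\sig M = \rank M - 2 [M_-] .
\end{equation}
Since $\sigma_{\{1,2\}}$ is killed by $z_2 \mapsto 1$, its signature is
an even multiple of $\xi_1 \xi_2$.  Now consider
$$h := \begin{pmatrix} \sin \theta_1 & b \\ b^* & \sin \theta_2
   \end{pmatrix} , \qquad b := \frac{1 + z_1 + z_2 - z_1 z_2}{2} .$$
We have $|b|^2 = 1 + \sin \theta_1 \sin \theta_2$, so $\det h = -1$ and
$h$ defines a form.  Its negative eigenline is the second coordinate axis
only at $(\pi/2 , -\pi/2)$, where $b$ has a nondegenerate zero.  The
negative line bundle therefore has degree $\pm 1$, and
$\sig h = \pm 2 \xi_1 \xi_2$.  It follows that
$\sig \sigma_{\{1,2\}} = \pm 2 \xi_1 \xi_2$.

Finally, let $J$ be even and let $i<j$ exceed all elements of $J$.
Linearity and naturality give
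$\sigma_{J \cup \{i\}} = \sigma_J \sigma_{\{i\}}$ and
$\sigma_{J \cup \{i,j\}} = \sigma_J \sigma_{\{i,j\}}$.  The formula
follows by induction. \Cox

\begin{cor} \label{cor:image}
The classes $[W_-]$ with $W \in G$ form the subgroup of $\Lambda^\odd$
generated by the elements $n(J) \xi_J$ with $|J|$ odd.
\end{cor}

\noindent{\sc Proof:} Diagonal matrices of monomials give all classes of
degree one.  Elementary matrices are homotopic to the identity, so
$[W] = [\det W]$ has degree one for every $W \in G$.
By~\eqref{eq:blocks}, $[W_-]$ agrees with $-\frac{1}{2} \sig W$ in degrees
three and higher.  Now apply Proposition~\ref{pr:sig}. \Cox

\section{Results on Hermitian forms} \label{sec:forms}

In this section we show that a continuous path of frames can be followed
by polynomial isometries, and that the outcome is unique up to a
factorable walk.  We begin with frames whose inner products are constant,
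where linear algebra over $\C$ suffices.

\subsection{When inner products are constant} \label{ss:rigid}

Fix $q$.  Call two frames $v,w$ \Em{adjacent} if $\ip{v}{w}$ is a
constant matrix.  A \Em{chain} is a finite sequence of frames, each
adjacent to the next.  Two chains with the same ends are
\Em{equivalent} if they are related by deleting or inserting repetitions,
and by exchanging $u,v,w$ with $u,w$ when these three frames are pairwise
adjacent.  This is homotopy of edge paths in the simplicial complex whose
simplices are the sets of pairwise adjacent frames.  The group $G_q$ acts
on this complex.

Let $S$ be the complex linear span of the columns of finitely many
pairwise adjacent frames, and let $v$ be one of them.  All inner products
on $S$ are constants.  Thus $S$ is the orthogonal sum of the span of $v$
and of $S \cap v^\perp$.  The latter is positive definite, because
$v^\perp$ is positive.  So $S$ is a nondegenerate Hermitian space over
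$\C$, of signature $(a,q)$ for some $a$, and the $A$-module it generates
is a copy of $I_{a,q}$.

Each complex linear isometry of $S$ therefore extends to an element of
$G_q$ that is the identity on $S^\perp$.  Let $G(S)$ be the group of
these extensions.  If $S \subseteq S'$ then $G(S) \subseteq G(S')$.  By
Witt's theorem over $\C$, the group $G(S)$ is transitive on the frames
whose columns lie in $S$.

Given a chain $\pi = (v_0 , v_1 , \ldots , v_m)$ that starts at the
standard frame, let $S_i$ be the span of $v_{i-1}$ and $v_i$.  Choose
$c_i \in G(S_i)$ with $c_i v_{i-1} = v_i$, and put
$g_\pi := c_m \cdots c_1$.  Then $g_\pi v_0 = v_m$.

\begin{lem} \label{lem:coset}
The coset $g_\pi \EE$ depends only on the equivalence class of $\pi$.
\end{lem}

\noindent{\sc Proof:} Suppose that $c \in G(S)$ fixes a frame $v = g v_0$
lying in $S$.  We claim that $g^{-1} c g \in \EE$.  Apply $g^{-1}$ to an
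orthonormal basis of $S \cap v^\perp$.  This gives a $p \times a$ matrix
$f$ over $A$ with $f^* f = I$, and $g^{-1} c g$ is the walk
$I + f (C - I) f^*$ for some coin $C$.  The walk
$$\begin{pmatrix} I - f f^* & f \\ f^* & 0 \end{pmatrix}$$
conjugates it to $I \oplus C$.  Since $\EE$ is normal, the claim follows.

Consequently, if $c , c' \in G(S)$ both send $v = g v_0$ to the same
frame, then $c g \EE = c' g \EE$.  Taking $S = S_i$ shows that the coset
does not depend on the choice of $c_i$.  Taking $S$ to be the span of
three pairwise adjacent frames $u,v,w$ shows that it is unchanged when
$u,v,w$ is replaced by $u,w$. \Cox

\subsection{Transport along continuous paths} \label{ss:transport}

Let $\osc (v,w)$ be the minimum of $\| \ip{v}{w} - C \|$ over constant
matrices $C$.  The next lemma is the key to what follows.

\begin{lem} \label{lem:cone}
Let $u_1 , \ldots , u_m , u_1$ be a closed chain with $m \leq 9$.  Suppose
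there is a frame $v$ with $\osc (u_i , v) \leq 1/10$ for all $i$.  Then
the chain is equivalent to a constant one.
\end{lem}

\noindent{\sc Proof:} Let $e_1 , \ldots , e_m$ be disjoint $q$-tuples of
new positive basis vectors, and put $u_i' := \sqrt{2} \, u_i + e_i$.
These are frames.  For each $i$ modulo $m$, the four frames
$u_i , u_{i+1} , u_i' , u_{i+1}'$ are pairwise adjacent.  It therefore
suffices to contract the closed chain formed by the $u_i'$, and we do so
by finding one frame adjacent to all of them.

Choose constants $C_i$ with $\| \ip{u_i}{v} - C_i \| \leq 1/10$, and set
$a_i := 2 (C_i - \ip{u_i}{v})$.  Then
$\| \sum_i a_i^* a_i \| \leq 36/100$.  By Lemma~\ref{lem:sos} there is a
matrix $x$, supported in further new coordinates, with
$\ip{x}{x} = I - \sum_i a_i^* a_i$.  Put
$$u := \sqrt{2} \, v + \sum_{i=1}^m e_i a_i + x .$$
Then $\ip{u}{u} = -I$, and
$\ip{u_i'}{u} = 2 \ip{u_i}{v} + a_i = 2 C_i$ is constant. \Cox

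Call $v$ and $w$ \Em{close} if $\osc (v,w) \leq 1/20$.  A \Em{short chain}
from $v$ to $w$ is one with at most three steps, all of whose members $u$
satisfy $\osc (u,v) \leq 1/10$.  Both notions are preserved by the action
of $G_q$ and by increasing $q$.

\begin{lem} \label{lem:short}
Close frames are joined by a short chain, which is unique up to
equivalence.  If $u,v,w$ are pairwise close, then the short chain from
$u$ to $v$, followed by that from $v$ to $w$, is equivalent to that from
$u$ to $w$.
\end{lem}

\noindent{\sc Proof:} Let $\| \ip{w}{v} - C \| \leq 1/20$ and put
$a := 2 (C - \ip{w}{v})$.  Take a $q$-tuple $e$ of new positive basis
vectors, and a matrix $x$ in further new coordinates with
$\ip{x}{x} = I - a^* a$.  The frames
$$v' := \sqrt{2} \, v + e a + x , \qquad w' := \sqrt{2} \, w + e$$
satisfy $\ip{w'}{v'} = 2C$, so $v , v' , w' , w$ is a chain.  For any
frame $u$ not involving the new coordinates,
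\begin{equation} \label{eq:osc}
\osc (v' , u) = \sqrt{2} \, \osc (v,u) , \qquad
\osc (w' , u) = \sqrt{2} \, \osc (w,u) .
\end{equation}
Taking $u = v$ shows that the chain is short.

Two short chains from $v$ to $w$ form a closed chain with at most six
steps, so they are equivalent by Lemma~\ref{lem:cone}.  For the last
assertion, construct all three short chains as above, using coordinates
that are new for $u$, $v$ and $w$.  They form a closed chain with nine
steps.  By~\eqref{eq:osc}, Lemma~\ref{lem:cone} applies to it with $u$ as
the reference frame. \Cox

Let $\Gt$ be the set of pairs $(W , \gamma)$, where $W \in G$ and $\gamma$
is a homotopy class of paths of continuous frames from $v_0$ to $W v_0$.
Here both $p$ and $q$ may be increased.  This set is a group under
$$(W , \gamma) (W' , \gamma') := (W W' , \, \gamma \cdot W \gamma') ,$$
where $\gamma \cdot W \gamma'$ is $\gamma$ followed by $W \gamma'$.  By
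Section~\ref{ss:K}, an isometry $W$ lifts to $\Gt$ exactly when
$[W_-] = 0$, and the pairs $(I , \gamma)$ form a subgroup isomorphic to
$\Lambda^\ev$.

\begin{thm}[cancellation] \label{th:transport}
\hfill
\begin{enumerate}
\item[(i)] If a frame $v$ is joined to $v_0$ by a path of continuous
frames, then $v = g v_0$ for some $g \in G_q$.
\item[(ii)] There is a homomorphism $\rho : \Gt \to \QQ$ that sends a
walk $U$, paired with the constant path, to the class of $U$.  It
vanishes on $(I , \gamma)$ when the frames of the loop $\gamma$ do not
depend on $\zz$.
\end{enumerate}
\end{thm}

\noindent{\sc Proof:} Call a frame $v$ an approximant of a continuous
frame $u$ if $\| v - u \| \leq 1 / (200 \|u\|)$.  Approximants exist by
Lemma~\ref{lem:dense}.  Since $\|u\| \geq 1$, two approximants $v,v'$ of
the same $u$ satisfy $\| \ip{v}{v'} + I \| < 1/90$.  Hence, in any
compact family of continuous frames, approximants of sufficiently near
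members are close.

Let $\gamma$ be a path whose ends are frames.  Subdivide it finely and
choose an approximant at each division point, the ends approximating
themselves.  Joining consecutive approximants by short chains produces a
chain $\pi (\gamma)$.  By Lemma~\ref{lem:short}, its equivalence class is
unchanged when a division point is inserted or an approximant is
replaced.  Given a homotopy of paths with fixed ends, choose approximants
at the vertices of a fine triangulation of the parameter square.
Applying Lemma~\ref{lem:short} to each triangle shows that the class of
$\pi (\gamma)$ depends only on the homotopy class of $\gamma$.

The construction respects concatenation and increase of $q$.  It also
commutes with each $W \in G_q$, since $W$ preserves short chains and
sends sufficiently accurate approximants to approximants.

For~(i), take $g := g_{\pi (\gamma)}$.  For~(ii), let
$(W , \gamma) \in \Gt$ and $\pi := \pi (\gamma)$.  The isometry
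$g_\pi^{-1} W$ fixes $v_0$, so it is a walk.  Define $\rho (W , \gamma)$
to be its class in $\QQ$.  This is well defined by Lemma~\ref{lem:coset},
and it is unchanged when $q$ is increased.

Let $(W' , \gamma')$ be a second pair, with chain $\pi'$.  The chain
belonging to the product is $\pi \cdot W \pi'$.  Since
$W G(S) W^{-1} = G(WS)$, we may take
$g_{\pi \cdot W \pi'} = W g_{\pi'} W^{-1} g_\pi$.  Then
$$g_{\pi \cdot W \pi'}^{-1} \, W W'
   = (g_\pi^{-1} W) \, (g_{\pi'}^{-1} W') ,$$
so $\rho$ is a homomorphism.  For the constant path we may take
$g_\pi = I$.  Finally, frames that do not depend on $\zz$ are pairwise
adjacent, so a loop of them gives a chain equivalent to a constant one.
\Cox

\subsection{Positive forms}

A \Em{projection} is a matrix $P$ over $A$ with $P = P^* = P^2$.  Its
range is a positive form.  Part~(i) of the cancellation theorem is enough
to classify such forms stably.

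\begin{thm} \label{th:positive}
Every positive form over $A_d$ is isometric to the range of a projection.
There is an invariant $\ee (M) \in \Gamma^\odd_d$ of positive forms that
is additive under orthogonal sums, takes every value, and vanishes if and
only if $M \oplus I_a \cong I_b$ for some $a$ and $b$.
\end{thm}

\noindent{\sc Proof:} Write $A^n = M \oplus M'$ as modules.  Extend the
pairing of $M$ to $A^n$ by making $M'$ orthogonal to $M$ and giving $M'$
the restriction of the standard pairing.  The Gram matrix is positive
definite on $\torus$, so it equals $X^* X$ by Lemma~\ref{lem:sos}.  Then
$X$ embeds $M$ isometrically in some $I_N$.  The image is an orthogonal
summand, which proves the first assertion.

By~\eqref{eq:rank}, a positive form $M$ of rank $r$ has the same
signature as $I_r$.  Proposition~\ref{pr:sig} now gives
$M \oplus I_{q,q} \cong I_{r+q , q}$ for some $q$.  In particular there
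are a frame $v$ and an integer $a$ with
\begin{equation} \label{eq:perp}
v^\perp \cong M \oplus I_a .
\end{equation}
Define $\ee (M)$ to be the image of $[v]$ in $\Gamma^\odd_d$.

Suppose $v'$ is another such frame.  After increasing $p$ and $q$, the
two frames lie in the same $I_{p,q}$ and have isometric complements.  Thus
$v' = W v$ for some $W \in G$.  By~\eqref{eq:blocks} and
Corollary~\ref{cor:image}, $[v]$ and $[v']$ have the same image.  So $\ee$
is well defined.  It is additive, and it vanishes on each $I_a$.

Any class in $\Lambda^\odd$ is represented by a pointwise invertible
matrix $Y$ over $A$, by polynomial approximation.  After scaling,
$Y^* Y - I$ is positive definite, hence equal to some $X^* X$.  Then $X$
and $Y$ are the blocks of a frame $v$, and $\ee (v^\perp)$ is the image of
the given class.  So $\ee$ takes every value.

Finally, suppose that $\ee (M) = 0$, and let $v$ satisfy~\eqref{eq:perp}.
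By Corollary~\ref{cor:image}, $[Wv] = 0$ for some $W \in G$.  After
increasing $q$, the frame $Wv$ is therefore joined to $v_0$ by a path.  By
Theorem~\ref{th:transport}(i), $v$ lies in the orbit of $v_0$.  Hence,
after increasing $p$, we have $v^\perp \cong I_p$. \Cox

\section{Application to quantum random walks} \label{sec:app}

\subsection{The index}

We first measure what a walk carries across a hyperplane, as is done in
one dimension in~\cite{Kit06,GNVW12}.  Let $B := A_{j-1}$ and $z := z_j$.
Give $\HH := B[z^{\pm 1}]^k$ the $B$-valued pairing that sends $(f,g)$ to
the coefficient of $z^0$ in $f^* g$.  Then $\HH$ is the orthogonal sum of
$\HH_+ := B[z]^k$ and $\HH_- := z^{-1} B[z^{-1}]^k$.  Walks of size $k$
over $A_j$ act on $\HH$ by isometries.

Suppose $U$ involves only the powers $z^0 , \ldots , z^N$.  Then
$U \HH_+ \subseteq \HH_+$, so
$$\HH_+ = U \HH_+ \oplus M(U) , \qquad M(U) := \HH_+ \cap U \HH_- .$$
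For two walks with no negative powers of $z$, this gives the orthogonal
decomposition
\begin{equation} \label{eq:flow}
M(UV) = M(U) \oplus U M(V) .
\end{equation}
Taking $V = z^N U^{-1}$ shows that $M(U)$ is an orthogonal summand of
$M(z^N I) = I_{kN}$.  It is therefore a positive form over $B$.

For a walk $U$ over $A_d$ and $1 \leq j \leq d$, let $U_j$ be obtained by
setting $z_{j+1} = \cdots = z_d = 1$.  Using~\eqref{eq:split}, define the
\Em{index} by
\begin{equation} \label{eq:ind}
\ind U := \Big ( \ee \big ( M (z_j^N U_j) \big ) \Big )_{1 \leq j \leq d}
   \in \Gamma^\ev_d ,
\end{equation}
where $N$ is large.  By~\eqref{eq:flow} and Theorem~\ref{th:positive},
this does not depend on $N$, is unchanged by idle chiralities, and is
additive under products.

\subsection{Factorization}

\begin{thm} \label{th:main}
For every $d \geq 1$, the index induces an isomorphism
$$\UU / \EE \;\cong\; \Gamma^\ev_d \;\cong\; \bigoplus_{m \geq 3}
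   \left ( \Z / 2^{m-2} \Z \right )^{\binom{d}{2m}} .$$
In particular, all walks on $\Z^d$ are factorable if and only if
$d \leq 5$.
\end{thm}

\noindent{\sc Proof:} For a coin or a shift, each form in~\eqref{eq:ind}
has an orthonormal basis.  So the index vanishes on $\EE$.

Let $P$ be a projection over $A_{j-1}$, and consider the walk
\begin{equation} \label{eq:generator}
U := z_j P + I - P .
\end{equation}
Here $M(U_j)$ is the range of $P$.  For $i<j$ we have $U_i = I$, and for
$i>j$ the walk $U_i$ does not involve $z_i$.  Thus only the $j$th
component of $\ind U$ can be nonzero, and by Theorem~\ref{th:positive} it
can take any value.  It follows that the index maps $\QQ$ onto
$\Gamma^\ev_d$.

To bound $\QQ$ from above, restrict $\rho$ to the pairs $(I , \gamma)$.
This gives a homomorphism $\partial : \Lambda^\ev \to \QQ$, about which
we prove two lemmas.

\begin{lem} \label{lem:onto}
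The map $\partial$ is surjective.
\end{lem}

\begin{lem} \label{lem:kernel}
For every even set $J$ we have $\partial (n(J) \xi_J) = 0$.
\end{lem}

Together they show that $\QQ$ is a quotient of the finite group
$\Gamma^\ev_d$.  The surjection $\ind : \QQ \to \Gamma^\ev_d$ must then be
a bijection. \Cox

\noindent{\sc Proof of Lemma~\ref{lem:onto}:} Let $U$ be a walk.
Multiplying by a coin and a shift, we may assume that $\det U = 1$.  Then
$U$ is stably a product of elementary matrices, so $[U] = 0$ in
$\Lambda^\odd$.  Regarded as an element of $G$, the walk $U$ thus has
signature zero.  By Proposition~\ref{pr:sig}, its class in $L_1 (A)$
vanishes.

Hence $U$ is congruent modulo $[G,G]$ to some $H(g)$.  Since $K_1 (A)$ is
the group of units, we may take $g = \lambda \zz^\sv$, of size one.
Comparing determinants gives
$(\lambda / \bar{\lambda}) \zz^{2 \sv} = 1$.  So $H(g)$ lies in the
perfect group $SU(1,1)$, and $U \in [G,G]$.

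For isometries $W , W'$ of the same $I_{p,q}$ we have
$$[W , W'] \oplus I \oplus I = \left [ W \oplus W^{-1} \oplus I , \;
   W' \oplus I \oplus W'^{-1} \right ] .$$
The negative blocks of both isometries on the right have class zero, so
both lift to $\Gt$.  Therefore $U$ has a lift $(U , \gamma)$ that is a
product of commutators in $\Gt$.  As $\QQ$ is abelian,
$\rho (U , \gamma) = 0$.

Since $U v_0 = v_0$, the path $\gamma$ is a loop.  The pair
$(U , \gamma)$ is the product of $(I , \gamma)$ and of $U$ with the
constant path.  By Theorem~\ref{th:transport}(ii), the class of $U$ in
$\QQ$ is $- \partial \gamma$. \Cox

\noindent{\sc Proof of Lemma~\ref{lem:kernel}:} The class
$\xi_\emptyset = 1$ is represented by a loop of frames that do not depend
on $\zz$, so $\partial$ kills it.

Next, let $M$ be a free form and let $i \neq j$.  We claim that
\begin{equation} \label{eq:killed}
\partial \big ( \xi_i \xi_j [M_-] \big ) = 0 .
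\end{equation}
Identify $(I_3 \otimes M) \oplus - (I_3 \otimes M)$ with a standard form
$I_{n,n}$.  With $w_1 , w_2$ as in Lemma~\ref{lem:symbol}, put
$$W_a (t) := (w_a (t) \otimes 1_M) \oplus I , \qquad a = 1 , 2 .$$
These are paths of continuous isometries leading from $I$ to two
commuting elements of $G$.  Applying them to $v_0$ gives two elements of
$\Gt$.  The pointwise product of two such paths is homotopic to the
concatenation that defines the product in $\Gt$.  Hence the commutator of
our two elements is $(I , \gamma)$, where
$$\gamma (t) = \big ( (\ell (t) \otimes 1_M) \oplus I \big ) \, v_0 .$$
Since $\rho$ kills commutators, $\partial \gamma = 0$.

By~\eqref{eq:blocks}, applied over $S^1 \times \torus$, the class of
$\gamma$ is that of the negative block of this loop of isometries.  We
compute it in a splitting induced by $M = M_+ \oplus M_-$, which the loop
preserves.  The negative block is then $\ell \otimes 1_{M_-}$ together
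with an identity block.  Its class is $\pm \xi_i \xi_j [M_-]$ by
Lemma~\ref{lem:symbol}.  This proves~\eqref{eq:killed}.

Taking $M = I_{0,1}$ gives $\partial (\xi_i \xi_j) = 0$, which is the
case $|J| = 2$.  If $|J| = 2m \geq 4$, write $J = J' \cup \{ i,j \}$ with
$|J'| = 2m-2$, and let $M$ be a free form representing $\sigma_{J'}$.  By
Proposition~\ref{pr:sig} and~\eqref{eq:rank},
$[M_-] = r \pm 2^{m-2} \xi_{J'}$ for some integer $r$.
Then~\eqref{eq:killed} and the case $|J|=2$ give
$\partial (2^{m-2} \xi_J) = 0$. \Cox

\begin{unremark}
The proof also gives a normal form.  In any dimension, a walk is the
product of a factorable walk and of one walk~\eqref{eq:generator} for
each $j$ with $6 \leq j \leq d$.
\end{unremark}

\subsection{One-parameter families}

By a \Em{family} we mean walks $U_t$, $0 \leq t \leq 1$, of a fixed size,
whose exponents lie in a fixed finite set and whose coefficients are
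continuous in $t$.

\begin{thm} \label{th:deform}
After adjoining idle chiralities, two walks on $\Z^d$ can be joined by a
family if and only if they have the same drift and the same index.  For
$d \leq 5$ the drift is the only invariant.
\end{thm}

\noindent{\sc Proof:} Suppose $U$ and $V$ have the same invariants.  By
Theorem~\ref{th:main}, $U^{-1} V$ is factorable, and it has drift zero.
Permutation matrices are coins, so we may write it as a product of coins
and of shifts of the special form $\zz^\sv \oplus I$.  Deform each coin
to the identity.  The remaining shifts multiply to $I$, because the drift
is zero.  Multiplying this family by $U$ joins $V$ to $U$.

Conversely, the drift is clearly constant in a family.  The walks of a
given size with a given finite set of allowed exponents form a real
algebraic set.  Two points in one of its components are joined by a
semialgebraic path.  By Puiseux's theorem, this path consists, after
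reparametrization, of finitely many arcs that are analytic up to and
including their endpoints.  It therefore suffices to show that the index
is constant near $t=0$ when the coefficients of $U_t$ lie in
$\C \{ t \}$.

In that case, each form in~\eqref{eq:ind} is the specialization of a form
$M_t$ over the ring
$B := \C \{ t \} [z_1^{\pm 1} , \ldots , z_{j-1}^{\pm 1}]$.
By~\eqref{eq:base} and Theorem~\ref{th:NR}, setting $t=0$ gives an
isomorphism $L_0 (B) \to L_0 (A_{j-1})$.  Hence $M_t$ has the same class
as $I_r$, where $r$ is its rank.  So there is a frame $v_t$ over $B$
satisfying~\eqref{eq:perp}.  The finitely many power series involved
converge for small real $t$.  The class $[v_t]$ is then constant by
continuity, and so is $\ee (M_t)$. \Cox

\subsection{A walk in dimension six}

We now describe the first nonfactorable walk.  Let
$\alpha_1 , \ldots , \alpha_5$ be anticommuting Hermitian matrices of
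size four, each with square $I$.  Consider the Wilson--Dirac matrix
$$Y := \sum_{j=1}^5 \alpha_j \sin \theta_j
   + i \Big ( 4 - \sum_{j=1}^5 \cos \theta_j \Big ) I .$$
With $b_j := 1 - \cos \theta_j = |1 - z_j|^2 / 2$, we find that
$$Y^* Y = \Big [ \sum_j (2 b_j - b_j^2) + \Big ( \sum_j b_j - 1 \Big )^2
   \Big ] I = \Big [ 1 + 2 \sum_{j<l} b_j b_l \Big ] I .$$
Let $X$ be the column with the ten blocks
$2^{-1/2} (1 - z_j)(1 - z_l) I$ for $j<l$.  Then $X$ and $Y$ are the
blocks of a frame $v$ in $I_{40,4}$ over $A_5$.

The six real coefficients in $Y$ define, after normalization, a map from
the five-torus to $S^5$.  The point $(0 , \ldots , 0 , -1)$ has the single
regular preimage $\theta = 0$, so the degree is $\pm 1$.  Clifford
multiplication generates $K^1 (S^5)$ by~\cite{ABS64}.  Therefore
$[v] = \pm \xi_1 \cdots \xi_5$, and $\ee (v^\perp) \neq 0$.  Let $P$ be
the projection with range isometric to $v^\perp$ that is constructed in
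Theorem~\ref{th:positive}.  Then
$$U := z_6 P + I - P$$
has the nonzero index in $\Gamma^\ev_6 = \Z/2$.  Thus $U^2$ is
factorable, while $U$ cannot even be deformed to a factorable walk.

The obstruction is not an artifact of the unit cell.  To \Em{regroup} a
walk is to treat each cube of side $N$ as one site with $k N^d$
chiralities.

\begin{pr} \label{pr:regroup}
For even $d$, the component of the index belonging to
$J = \{ 1 , \ldots , d \}$ is unchanged by regrouping.  In particular, no
regrouping of the walk above is factorable.
\end{pr}

\noindent{\sc Proof:} Regrouping is restriction of scalars to Laurent
polynomials in $z_1^N , \ldots , z_d^N$, with the monomials $\zz^\sv$,
$0 \leq s_j < N$, as an orthonormal basis.  It does not change the spaces
$\HH_\pm$ for the variable $z_d$.  So the last form in~\eqref{eq:ind} is
replaced by its restriction of scalars, and the same may be done with a
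frame $v$ satisfying~\eqref{eq:perp}.  This replaces $[v]$ by its direct
image under the covering $z_j \mapsto z_j^N$ of the $(d-1)$-torus.  The
top coefficient of a class is the integral of its Chern character, which
is preserved by direct image under a covering. \Cox

\subsection{Generating functions and bound states}

We return to the spacetime generating function $(I - tU)^{-1}$, whose
pole variety governs the asymptotics in~\cite{BBBP11}.  The model studied
there has a single coin $C$ and a single shift $D$ with distinct steps.

\begin{cor} \label{cor:GF}
Let $U$ be a walk on $\Z^d$ and let $e$ be the order of its index, so
that $e=1$ when $d \leq 5$.  There are a QRW $DC$ with distinct steps and
integers $L \geq 1$, $n \geq 0$ such that $(I - t^L U)^{-1}$ is a
diagonal block of $(I - t DC)^{-1}$ and
$$\det (I - t DC) = (1 - t^L)^n \det (I - t^L U)^e .$$
\end{cor}

\noindent{\sc Proof:} The direct sum of $e$ copies of $U$ has index zero.
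By Theorem~\ref{th:main}, we may write
$U^{\oplus e} \oplus I_n = D_1 C_1 \cdots D_L C_L$.  We may assume that
all the exponents occurring in the $D_l$ are distinct.  Indeed, each
factor $D_l C_l$ can be split into the two factors $D_l D_l'$ and
$D_l'^{-1} C_l$, where the shifts $D_l'$ have generic exponents.

Form the block matrix with $D_l C_l$ in position $(l , l+1)$, indices
being taken modulo $L$, and zeros elsewhere.  It equals $DC$, where
$D := \bigoplus_l D_l$ and $C$ is a coin.  Block elimination gives
$\det (I - t DC) = \det (I - t^L D_1 C_1 \cdots D_L C_L)$.  The first
diagonal block of $(I - t DC)^{-1}$ is
$(I - t^L D_1 C_1 \cdots D_L C_L)^{-1}$.  Both assertions follow. \Cox

Theorem~\ref{th:positive} also has a meaning for bound states.  Suppose
that the orthogonal projection $P$ onto an eigenspace of a walk has
finite range.  One may ask whether the eigenspace has an orthonormal
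basis consisting of the translates of finitely many finitely supported
states.  This question is studied in~\cite{SHR21}, chiefly in one
dimension.  Such a basis is the same thing as an isometry from some $I_b$
onto the range of $P$ over $A$.  We obtain the following stable answer.

\begin{cor} \label{cor:bound}
Let $P$ be a translation invariant orthogonal projection of finite range
on $\ell^2 (\Z^d) \otimes \C^k$.  If $d \leq 4$, then for some $a$ the
range of $P \oplus I_a$ has an orthonormal basis consisting of the
translates of finitely many finitely supported states.  For each
$d \geq 5$ there is a $P$ for which this fails for every $a$.
\end{cor}

\noindent{\sc Proof:} The group $\Gamma^\odd_d$ is trivial exactly when
$d \leq 4$.  Apply Theorem~\ref{th:positive}. \Cox

\end{document}
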